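# Attractive Bose gases do not nucleate vortices in an axially symmetric harmonic trap

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider $N$ particles in an axially symmetric harmonic trap, with arbitrary attractive pair forces. We prove the sharp operator inequality $H\ge E_0+2|L|$ between energy and angular momentum, for every $N$ and every coupling strength. Hence rotation below the trap frequency does not change the ground state. We also show that the lowest state of each angular momentum is unique and is a pure centre-of-mass rotation, as Wilkin, Gunn and Smith found in the weak-coupling limit. We then prove the mean-field counterparts. Ground states of the focusing nonlinear Schrödinger equation with a constant magnetic field in dimensions two and three are positive and axially symmetric, up to phase and magnetic translation, for every field strength. The planar attractive Gross–Pitaevskii minimizer is unique and vortex-free for all couplings below collapse and all speeds below the trap frequency.

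## 1. Introduction

Correggi, Guo and Luo [CGL] ask whether a rotating attractive condensate breaks rotational symmetry by nucleating vortices, as a repulsive one does, or by another mechanism. They answer this asymptotically for the Gross–Pitaevskii (GP) functional with a rapidly rotating quartic trap.

Behind their question is a prediction that goes back to [WGS]: in a harmonic trap, an attractive gas never forms vortices, and stores all its angular momentum in its centre of mass. We prove this prediction with no small or large parameter, both for the many-body Hamiltonian and in GP theory.

### 1.1 The many-body theorem

Let $d\ge2$. Write $x=(z,y)\in\mathbb C\times\mathbb R^{d-2}$ and $r=|z|$. We use $t_\pm=\max(\pm t,0)$.

A real potential $v$ on $\mathbb R^d$ is **attractive** if it depends only on $(r,y)$, is nondecreasing in $r>0$, and satisfies $v\in L^q_{\rm loc}$ and $v_-\in L^q+L^\infty$ for some $q>d/2$. Examples are square wells, Gaussian wells, $-1/|x|$ and $|x|^4$. We call $v$ **active** if it is not a.e. equal to a function of $y$ alone.

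On $L^2(\mathbb R^{dN})$ consider

$$H=\sum_{j=1}^N\big(-\Delta_j+|z_j|^2+U_j(x_j)\big)+\sum_{i<j}w_{ij}(x_i-x_j),\qquad E_0=\inf\operatorname{spec}H, \tag{1}$$

where all $U_j$ and $w_{ij}$ are attractive. This operator commutes with the angular momentum $L=-i\sum_j\partial_{\theta_j}$. In the frame rotating at speed $\Omega$, the Hamiltonian is $H-2\Omega L$, defined on each eigenspace of $L$. The trap frequency corresponds to $|\Omega|=1$.

For $N$ particles, $z$ and $y$ denote $(z_1,\dots,z_N)$ and $(y_1,\dots,y_N)$. We put $\partial_j=\partial/\partial z_j$ and $\partial=(\partial_1,\dots,\partial_N)$, so that $|\nabla_z\phi|^2=2|\partial\phi|^2+2|\bar\partial\phi|^2$.

**Theorem 1.**

(a) $H\ge E_0+2|L|$.

(b) Suppose that $E_0$ is an eigenvalue, with eigenfunction $\Psi_0>0$. Let $\Psi=\phi\Psi_0$ lie in the form domain of $H$, with $L\Psi=m\Psi$ and $m\ge0$. Then

$$\langle\Psi,(H-E_0-2m)\Psi\rangle\ \ge\ \int\big(2|\bar\partial\phi|^2+|\nabla_y\phi|^2\big)\Psi_0^2 . \tag{2}$$

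If the left side vanishes, then $\phi$ is a homogeneous holomorphic polynomial $P(z)$ of degree $m$. Moreover $\partial_jP=0$ whenever $U_j$ is active, and $\partial_iP=\partial_jP$ whenever $w_{ij}$ is active.

The eigenvalue assumption holds if $d=2$, or if the $U_j$ confine the $y$ directions.

**Corollary 2.** Let $U_j=U$ and $w_{ij}=w$ with $w$ even, and let $E_0$ be an eigenvalue. The following hold both on $L^2(\mathbb R^{dN})$ and on its bosonic subspace.

(i) For $|\Omega|<1$, the unique ground state of $H-2\Omega L$ is $\Psi_0$. If $U$ is active, this also holds for $|\Omega|=1$.

(ii) Let $U$ depend only on $y$, and let $w$ be active. The lowest energy at angular momentum $m\ge0$ is exactly $E_0+2m$. Up to a constant factor, the only state attaining it is

$$(z_1+\dots+z_N)^m\,\Psi_0 .$$

Attraction is essential. For $N=d=2$, $U=0$ and $w=\varepsilon e^{-|x|^2}$ with small $\varepsilon>0$, first-order perturbation theory shows that $(z_1-z_2)^2e^{-|z|^2/2}$ violates (a).

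### 1.2 The nonlinear theorems

Let $A(x)=x^\perp=(-x_2,x_1,0,\dots,0)$, $\nabla_A=\nabla-iA$ and $H^1_A=\{u\in L^2:\nabla_Au\in L^2\}$. For $d=2,3$, every nonzero constant magnetic field reduces to this one by rotation, scaling and a change of gauge. The magnetic translations are

$$(T_\xi u)(z,y)=e^{i\xi^\perp\cdot z}\,u(z-\xi,y),\qquad \xi\in\mathbb R^2 .$$

Put $e(v)=\inf\operatorname{spec}(-\Delta+r^2+v)$ on $L^2(\mathbb R^d)$, so that $e(0)=2$.

Let $2<p<2d/(d-2)$, and let $U$ be smooth, attractive and bounded below. We consider the two usual notions of ground state:

$$\text{(M)}\qquad \text{minimize }\int\big(|\nabla_Au|^2+U|u|^2-c|u|^p\big)\ \text{ subject to }\|u\|_2=1,\qquad c>0;$$

$$\text{(S)}\qquad \text{minimize }\ \|u\|_p^{-2}\int\big(|\nabla_Au|^2+(U+\lambda)|u|^2\big),\qquad \lambda>-e(U).$$

**Theorem 3.** Every minimizer of (M) or (S) has the form $e^{i\alpha}T_\xi f$. Here $f=f(r,y)>0$ is itself a minimizer, and $\partial_r(e^{r^2/2}f)<0$ for $r>0$. If $U$ is active, then $\xi=0$.

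For $d=2$ and $U=0$, the minimizer of (S) is unique up to magnetic translations and constant factors.

By scaling, Theorem 3 applies to a condensate in a smooth axially symmetric trap $V$ rotating at any speed $\Omega\neq0$ for which $V-\Omega^2r^2$ is bounded below and nondecreasing in $r$. This includes quadratic-plus-quartic traps up to the harmonic frequency.

Now let $d=2$ and $\Sigma=\{u\in H^1:|x|u\in L^2\}$. Let $a^*$ be the best constant in

$$\tfrac{a^*}{2}\|u\|_4^4\le\|u\|_2^2\|\nabla u\|_2^2 , \tag{3}$$

and put $\mathcal E_a(u)=\int\big(|\nabla u|^2+|x|^2|u|^2-\tfrac a2|u|^4\big)$.

**Theorem 4.** For every $0<a<a^*$ there is a positive radial normalized function $Q_a$ such that every normalized $u\in\Sigma$ satisfies

$$\mathcal E_a(u)\ \ge\ \mathcal E_a(Q_a)+2\,|\langle u,Lu\rangle| . \tag{4}$$

Equality holds if and only if $u$ or $\bar u$ has the form $e^{i\alpha}T_\xi Q_a$. In particular:

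- For every $|\Omega|<1$, $Q_a$ is the unique normalized minimizer of $\mathcal E_a(u)-2\Omega\langle u,Lu\rangle$, up to a phase.
- For $\Omega=1$, the minimizers are the functions $e^{i\alpha}T_\xi Q_a$.
- The minimizers of $\mathcal E_a$ at prescribed $\langle u,Lu\rangle=\ell\ge0$ are the functions $e^{i\alpha}T_\xi Q_a$ with $|\xi|^2=\ell$.

This also identifies the soliton in a shallow ring-shaped trap, for every stable coupling.

**Corollary 5.** Fix $0<a<a^*$. For $\kappa>0$, let $u$ be a normalized minimizer of

$$\int_{\mathbb R^2}\Big(|(\nabla-i\Omega x^\perp)u|^2+\kappa\Omega^2(|x|^2-1)^2|u|^2-\tfrac a2|u|^4\Big).$$

As $\kappa\to0$, uniformly in $\Omega\ge1$,

$$\inf_{\alpha,\xi}\big\|\Omega^{-1/2}u(\cdot/\sqrt\Omega)-e^{i\alpha}T_\xi Q_a\big\|_2\to0 .$$

### 1.3 Previous results

*Many-body theory.* Wilkin, Gunn and Smith [WGS] found the centre-of-mass states for a contact attraction in the lowest Landau level, that is, to first order in the coupling. See also [Mo]. Later work supported the absence of vortices by mean-field computations [LCS] and few-orbital many-body computations [T].

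For one particle in a magnetic field and a monotone potential, Avron, Herbst and Simon [AHS] proved that the ground state has zero angular momentum; see also [BS]. Two particles in a harmonic trap reduce to this case. For $N\ge3$ I know of no earlier proof outside perturbative regimes and explicitly solvable models. Theorem 1 is the main new result of this paper.

*GP theory.* Uniqueness and absence of vortices were known in three perturbative regimes: $a$ close to $a^*$ at fixed $|\Omega|<1$ [GLY], small $\Omega$ [GLP], and small mass [AGLM]. Theorem 4 covers the whole stable range.

*Magnetic NLS.* Esteban and Lions [EL] proved that ground states exist. Bonheure, Nys and Van Schaftingen [BNV] proved symmetry and uniqueness for weak fields. Dolbeault, Esteban, Laptev and Loss [DELL] gave numerical evidence in the plane and left symmetry for general field strength open. Theorem 3 answers this question.

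For the nonlocal Pekar functional, see [GWY] on weak fields and [WZ] on axial symmetry. I have not been able to compare with the symmetry proof in [WZ], and it may overlap with the one-body argument of Section 4.

*What is not proved.* We do not treat traps without axial symmetry, fields of rank greater than two in $d\ge4$, or uniqueness of the positive profile in $d\ge3$. The model of [CGL] has the fixed coefficient $\kappa=1/8$, which Corollary 5 does not cover.

### 1.4 Method

For convex potentials, $e^{|z|^2/2}\Psi_0$ is log-concave by the argument of Brascamp and Lieb [BL]. This fails for short-range attractions. We show that it is still a limit of *sums* of rotation-invariant log-concave functions. Cones of this kind go back to Sherman [Sh]. The Poincaré inequality that we need is linear in the weight, so it survives summation.

For a single log-concave weight we prove that inequality by Hörmander's $L^2$ identity [H] and induction on the angular momentum. The induction is related to the improved Poincaré inequality for even functions in [CFM]. See [BC] for another use of circular symmetry with complex Gaussian measures.

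Section 4 uses the level-set idea in Erdős's magnetic Faber–Krahn inequality [E]. Section 6 uses a sign-change argument in the tradition of [K].

## 2. A Poincaré inequality at fixed angular momentum

A function $\phi$ has **degree $m$** if $\phi(e^{i\theta}z)=e^{im\theta}\phi(z)$ for all $\theta$. Equivalently, $L\phi=m\phi$. Let $\mathcal P$ be the set of bounded log-concave functions $g:\mathbb C^N\to[0,\infty)$ of degree $0$. It is closed under products.

We use Prékopa's theorem: marginals of log-concave functions are log-concave [BL].

**Lemma 6.** Let $g\in\mathcal P$, and let $\phi\in C_c^\infty(\mathbb C^N)$ have degree $m\ge0$. Then

$$\int|\partial\phi|^2\,g\,e^{-|z|^2}\ \ge\ m\int|\phi|^2\,g\,e^{-|z|^2}.$$

*Proof.* By convolving with a narrow Gaussian, we may assume that $g$ is smooth and positive. Put $\varphi=|z|^2-\log g$. Convex functions are plurisubharmonic, so $(\partial_k\bar\partial_j\varphi)\ge I$ as a Hermitian matrix.

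We work in $L^2(e^{-\varphi})$. The formal adjoint of $\partial_j$ is $\delta_j=-\bar\partial_j+\bar\partial_j\varphi$, and $[\partial_k,\delta_j]=\partial_k\bar\partial_j\varphi$. Let $\Box=\sum_j\delta_j\partial_j\geq 0$. For $\phi\in C_c^\infty$,

$$\|\Box\phi\|^2=\sum_{j,k}\langle\partial_k\delta_j\partial_j\phi,\partial_k\phi\rangle\ \ge\ \sum_{j,k}\|\partial_k\partial_j\phi\|^2+\|\partial\phi\|^2 . \tag{5}$$

The operator $\Box$ is essentially self-adjoint on $C_c^\infty$. Indeed, suppose that $h\in L^2(e^{-\varphi})$ solves $(\Box+1)h=0$. It is smooth by ellipticity. For a real cutoff $\eta$,

$$0=\operatorname{Re}\langle(\Box+1)h,\eta^2h\rangle=\|\partial(\eta h)\|^2+\|\eta h\|^2-\|h\,\partial\eta\|^2 .$$

Letting $\eta\to1$ with $\|\nabla\eta\|_\infty\to0$ gives $h=0$. Since $\Box$ commutes with rotations, the test functions of degree $m$ form a core for its restriction $\Box_m$ to functions of degree $m$.

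We prove $\Box_m\ge m$ by induction. The case $m=0$ is trivial. If $\phi$ has degree $m\ge1$, each $\partial_j\phi$ has degree $m-1$. So (5) and the induction hypothesis give

$$\|\Box\phi\|^2\ge m\|\partial\phi\|^2=m\langle\phi,\Box\phi\rangle .$$

Hence $\operatorname{spec}\Box_m\subset\{0\}\cup[m,\infty)$. An element of the kernel is antiholomorphic, so its Taylor series contains only terms of degree at most $0$. The kernel of $\Box_m$ is therefore trivial, and $\Box_m\ge m$. ∎

## 3. Proof of the many-body theorem

The total potential in (1) is locally in the Kato class, and its negative part is in the Kato class. We use these standard consequences [Si]:

- $C_c^\infty$ is a form core for $H$, and $e^{-tH}$ preserves positivity.
- If $E_0$ is an eigenvalue, it is simple, and its eigenfunction $\Psi_0$ can be chosen continuous and strictly positive.

### 3.1 An invariant cone

Let $\mathcal C_0$ be the closure in $L^2(\mathbb C^N)$ of the finite sums of functions $e^{-|z|^2/2}g$ with $g\in\mathcal P$. Put

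$$\mathcal C=\{\Phi\in L^2(\mathbb R^{dN}):\ \Phi(\cdot,y)\in\mathcal C_0\text{ for a.e. }y\}.$$

This is a closed convex cone of nonnegative functions of degree $0$.

**Lemma 7.**

(i) Let $\chi(r,y)\ge0$ be bounded and nonincreasing in $r$. Multiplication by $\chi(x_j)$ or by $\chi(x_i-x_j)$ preserves $\mathcal C$.

(ii) For every operator $H$ of the form (1), $e^{-tH}\mathcal C\subset\mathcal C$.

(iii) If $E_0$ is an eigenvalue, then $\Psi_0\in\mathcal C$.

*Proof.* (i) Fix $y$. Outside a null set, $\chi(x_i-x_j)$ is a uniform limit of positive combinations of indicators of sets $\{|z_i-z_j|<R\}$, with $0<R\le\infty$. These sets are convex and rotation invariant, so their indicators belong to $\mathcal P$. The claim follows because $\mathcal P$ is closed under products. The same argument applies to $\chi(x_j)$.

(ii) Mehler's formula reads

$$e^{-t(-\Delta_z+|z|^2)}\big(e^{-|z|^2/2}g\big)=e^{-2Nt}e^{-|z|^2/2}\int g\big(e^{-2t}z+\sqrt{1-e^{-4t}}\,\zeta\big)\,\frac{e^{-|\zeta|^2}}{\pi^N}\,d\zeta .$$

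For $g\in\mathcal P$, the integral belongs to $\mathcal P$ by Prékopa's theorem. The operator $e^{t\Delta_y}$ averages the slices $\Phi(\cdot,y)$, so it also preserves $\mathcal C$.

If all $U_j$ and $w_{ij}$ are bounded, (i) applies to $e^{-tU_j}$ and $e^{-tw_{ij}}$. The Trotter product formula then proves (ii).

In general, replace each potential $v$ by the attractive potential $\max(-k,\min(v,l))$. Let $l\to\infty$ and then $k\to\infty$. By the monotone convergence theorems for forms [RS, Theorems S.14 and S.16], the semigroups converge strongly to $e^{-tH}$.

(iii) The function $e^{-|x|^2/2}$ belongs to $\mathcal C$. As $t\to\infty$, $e^{-t(H-E_0)}e^{-|x|^2/2}$ converges in $L^2$ to a positive multiple of $\Psi_0$. ∎

### 3.2 The inequality

Assume first that $E_0$ is an eigenvalue. For $\Psi=\phi\Psi_0\in C_c^\infty$, testing the eigenvalue equation with $|\Psi|^2/\Psi_0$ gives

$$\langle\Psi,(H-E_0)\Psi\rangle=\int|\nabla\phi|^2\Psi_0^2 . \tag{6}$$

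By density, (6) holds on the whole form domain, with $\phi\in H^1_{\rm loc}$.

Fix $m\ge0$. Let $\mathcal D_m$ be the space of functions $\phi$ of degree $m$ for which $\phi\Psi_0$ is in the form domain. For $\Phi\in\mathcal C$ bounded by a constant multiple of $\Psi_0$, define

$$B_\Phi(\phi)=\int\big(|\partial\phi|^2-m|\phi|^2\big)\,\Phi\Psi_0 .$$

We claim that

$$B_\Phi(\phi)\ge0\qquad\text{for all }\phi\in\mathcal D_m. \tag{7}$$

By Lemma 7(iii), for a.e. $y$ the weight $\Phi\Psi_0$ is an $L^1(\mathbb C^N)$ limit of finite sums of functions $ge^{-|z|^2}$ with $g\in\mathcal P$. Lemma 6 therefore gives (7) for $\phi\in C_c^\infty$.

The weight is locally bounded, and radial mollification preserves the degree. So (7) holds for compactly supported $\phi\in H^1$ of degree $m$. For general $\phi\in\mathcal D_m$, approximate $\phi\Psi_0$ in the form norm by test functions $\Psi_k$ of degree $m$. By (6), $\Psi_k/\Psi_0\to\phi$ in $H^1(\Psi_0^2\,dx)$. This proves (7).

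Identity (6) can be written as

$$\langle\Psi,(H-E_0-2m)\Psi\rangle=2B_{\Psi_0}(\phi)+\int\big(2|\bar\partial\phi|^2+|\nabla_y\phi|^2\big)\Psi_0^2 . \tag{8}$$

Together with (7), this proves (2). Complex conjugation handles $m<0$, and (a) follows.

If $E_0$ is not an eigenvalue, add $\varepsilon|y_j|^2$ to each $U_j$. The new operator has compact resolvent and lowest eigenvalue at least $E_0$. Apply (a) to it on test functions of degree $m$, and let $\varepsilon\to0$.

### 3.3 The case of equality

Suppose that the left side of (8) vanishes. Then $\bar\partial\phi=0$ and $\nabla_y\phi=0$. An entire function of degree $m$ is a homogeneous polynomial, so $\phi=P(z)$. Also $B_{\Psi_0}(P)=0$.

Suppose that $w_{12}$ is active, and put

$$\chi=2-\arctan w_{12}(x_1-x_2),\qquad 0<\chi<4 .$$

**Step 1: $B_{\chi\Psi_0}(P)=0$.** By Lemma 7(i), $\chi\Psi_0\in\mathcal C$. The function $s\mapsto s-\arctan s$ is increasing, so $H+\chi$ is again of the form (1). Hence $S_t=e^{-t(H+\chi-E_0)}$ preserves $\mathcal C$. Since $(H+\chi-E_0)\Psi_0=\chi\Psi_0$, we have

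$$\Psi_0=S_t\Psi_0+t\,\Phi_t,\qquad \Phi_t=\frac1t\int_0^tS_s(\chi\Psi_0)\,ds .$$

Both summands belong to $\mathcal C$. In particular $S_t\Psi_0\le\Psi_0$ for all $t$, and therefore $\Phi_t\le4\Psi_0$.

The quantity $B_\Phi(P)$ is linear in $\Phi$ and is nonnegative for both summands. Thus $B_{\Phi_t}(P)=0$. As $t\to0$, $\Phi_t\to\chi\Psi_0$ in $L^2$, and a.e. along a sequence. Dominated convergence gives the claim.

**Step 2: a transport equation.** Let $\Phi$ be $\Psi_0$ or $\chi\Psi_0$. Then $P$ is a null vector of the nonnegative form $B_\Phi$, so

$$\int\big(\partial P\cdot\overline{\partial\eta}-mP\bar\eta\big)\,\Phi\Psi_0=0 \tag{9}$$

for all test functions $\eta$ of degree $m$. Projecting $\eta$ onto degree $m$ does not change the integral, so (9) holds for all test functions.

Let $X=\sum_j(\partial_jP)\,\bar\partial_j$. Its coefficients are holomorphic, so its transpose is $-X$. By Euler's identity,

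$$X\big(\bar\eta e^{-|z|^2}\big)=\big(\partial P\cdot\overline{\partial\eta}-mP\bar\eta\big)e^{-|z|^2}.$$

With $F=e^{|z|^2}\Psi_0^2$, equation (9) therefore says that $XF=0$ and $X(\chi F)=0$ as distributions.

The function $F$ is positive, continuous and in $H^1_{\rm loc}$, so $X(1/F)=0$. Since $\chi F$ is locally bounded, we may test $X(\chi F)=0$ with $\eta/F$. This gives $X\chi=0$.

**Step 3: conclusion.** Use the coordinates $\zeta=z_1-z_2$ and $z'=(z_2,\dots,z_N)$. The function $\chi$ does not depend on $z'$, so

$$(\partial_1P-\partial_2P)\,\partial_{\bar\zeta}\chi=0 .$$

Since $\chi$ is real and $w_{12}$ is active, the distribution $\partial_{\bar\zeta}\chi$ does not vanish on $\{\zeta\ne0\}$. Its support is invariant under rotations of $\zeta$ and translations of $z'$. So the holomorphic polynomial $\partial_1P-\partial_2P$ vanishes on $\{|\zeta|=R\}\times\mathbb C^{N-1}$ for some $R>0$. It therefore vanishes identically.

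The same proof applies to any active $w_{ij}$. For an active $U_j$, take $\chi=2-\arctan U_j(x_j)$ and $\zeta=z_j$ to obtain $\partial_jP=0$. Theorem 1 is proved. ∎

**Proof of Corollary 2.** The function $\Psi_0$ is bosonic, because it is positive and unique.

Part (i) for $|\Omega|<1$ follows from $H-2\Omega L\ge E_0+2(1-|\Omega|)|L|$. If $U$ is active, Theorem 1(b) allows only constant polynomials $P$. This settles $|\Omega|=1$.

For (ii), put $\zeta=N^{-1/2}\sum_jz_j$. Then $H$ is the sum of $-\Delta_\zeta+|\zeta|^2$ and an operator in the remaining orthogonal coordinates. Hence $\Psi_0$ contains the factor $e^{-|\zeta|^2/2}$, and $\zeta^m\Psi_0$ has energy $E_0+2m$. Conversely, any state of degree $m$ with this energy is $P\Psi_0$, with $\partial_iP=\partial_jP$ for all $i,j$. So $P$ is a multiple of $\zeta^m$. ∎

## 4. A magnetic rearrangement inequality

From now on there is one particle. Let $u^*(\cdot,y)$ be the symmetric decreasing rearrangement of $|u(\cdot,y)|$ in the plane. We use the following standard facts; see [LL, Chapters 3 and 7].

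- $C_c^\infty$ is dense in $H^1_A$, and $|\nabla|u||\le|\nabla_Au|$.
- Rearrangement preserves $L^p$ norms and does not increase $\int U|u|^2$.
- It does not increase $\int|\nabla_z|u||^2$ (the Pólya–Szegő inequality).
- It is a contraction in $L^2$. By taking difference quotients, it does not increase $\int|\nabla_y|u||^2$.

We also use the Brothers–Ziemer theorem [BZ]. Let $0\le k\in H^1(\mathbb R^2)$ have compact support, and suppose that $\nabla k^*\ne0$ a.e. on $\{0<k^*<\sup k\}$. If $\|\nabla k\|_2=\|\nabla k^*\|_2$, then $k$ is a translate of $k^*$.

Write $D=\partial_r+r$.

**Lemma 8.** Let $u\in H^1_A(\mathbb R^2)$ and $f=u^*$. Then

$$\int|\nabla_Au|^2\ \ge\ \int\big(2f^2+(Df)_-^2\big). \tag{10}$$

Suppose in addition that $u$ is continuous and tends to zero at infinity, that $0<f\in C^1$, and that $Df<0$ for $r>0$. Then equality in (10) implies that $|u|$ is a translate of $f$.

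*Proof.* For a Borel function $h:(0,\infty)\to[0,1]$, put

$$G(t)=\int_0^ts\,h(s)\,ds,\qquad K(t)=\int_0^t\sqrt{1-h(s)^2}\,ds .$$

We first show that

$$\int|\nabla_Au|^2\ \ge\ \int|\nabla K(|u|)|^2+4\int G(|u|). \tag{11}$$

Suppose that $u$ and $h$ are smooth and compactly supported. On $\{u\ne0\}$ put $b=A-\operatorname{Im}(\nabla u/u)$. There we have $\operatorname{curl}b=2$ and $|\nabla_Au|^2=|\nabla|u||^2+|u|^2|b|^2$. The function $G(|u|)$ has compact support in $\{u\ne0\}$. Integration by parts gives

$$4\int G(|u|)=2\int G(|u|)\operatorname{curl}b\le2\int h(|u|)\,|\nabla|u||\,|u||b|\le\int\Big(h(|u|)^2|\nabla|u||^2+|u|^2|b|^2\Big).$$

This proves (11) in the smooth case.

A general $h$ is an a.e. limit of such functions, and a general $u$ is an $H^1_A$ limit of test functions. In both limits $K(|u|)$ converges in $L^2$ and $G(|u|)$ converges in $L^1$. So (11) follows by lower semicontinuity.

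Since $K$ is nondecreasing, $K(|u|)^*=K(f)$. The function $f(r)$ is monotone and locally absolutely continuous on $(0,\infty)$. Writing $G(f(r))=\int_r^\infty h(f)f|f'|$ and using Tonelli's theorem gives

$$4\int_{\mathbb R^2}G(f)=\int_{\mathbb R^2}2r\,h(f)f|f'| . \tag{12}$$

So (11) and the Pólya–Szegő inequality imply

$$\int|\nabla_Au|^2\ge\int\Big((1-h(f)^2)|f'|^2+2r\,h(f)f|f'|\Big).$$

Choose $h$ so that

$$h(f(r))=\min\{1,\ rf(r)/|f'(r)|\}\qquad\text{whenever }f'(r)<0 .$$

This is possible because such an $r$ is determined by $t=f(r)$: it is the radius of the disc $\{f>t\}$. The integrand becomes $2rf|f'|+(|f'|-rf)_+^2$. By (12) with $h=1$, the first term integrates to $2\int f^2$. This proves (10).

Under the additional assumptions, $h(f(r))<1$ for all $r>0$. So $K$ is strictly increasing on $[0,f(0)]$, and $\nabla K(f)\ne0$ away from the origin.

Equality in (10) forces equality in the Pólya–Szegő inequality for $k=K(|u|)$. That inequality holds separately for $\min(k,\varepsilon)$ and $(k-\varepsilon)_+$, so equality holds for $(k-\varepsilon)_+$. By Brothers–Ziemer, $(k-\varepsilon)_+$ is a translate of its rearrangement for every small $\varepsilon>0$. The centre is the maximum point of $k$, so it does not depend on $\varepsilon$. Hence $|u|$ is a translate of $f$. ∎

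For $0\le f=f(r,y)\in H^1(\mathbb R^d)$, define

$$\mathcal R(f)=\int\big(2f^2+(Df)_-^2+|\nabla_yf|^2\big).$$

Applying Lemma 8 to each slice gives

$$\int|\nabla_Au|^2\ge\mathcal R(u^*)\qquad\text{for all }u\in H^1_A(\mathbb R^d). \tag{13}$$

The true magnetic energy of $f$ has $(Df)^2$ in place of $(Df)_-^2$. The next lemma shows that this loss does not lower the ground state energy in an attractive potential.

**Lemma 9.** If $v$ is attractive and $0\le f=f(r,y)\in H^1$, then

$$\mathcal R(f)+\int vf^2\ge e(v)\|f\|_2^2 .$$

*Proof.* We have $(Df)_-\le|\partial_rf|$. By truncation and dominated convergence, we may therefore assume that $f$ is bounded and compactly supported. By adding $\varepsilon|y|^2$ to $v$ and letting $\varepsilon\to0$ at the end, we may also assume that $e(v)$ is an eigenvalue. Let $\psi>0$ be its eigenfunction.

Radial log-concave functions on $\mathbb C$ are nonincreasing. So Lemma 7(iii) with $N=1$ shows that $e^{r^2/2}\psi$ is nonincreasing in $r$. In other words,

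$$D\psi\le0 . \tag{14}$$

Test the equation for $\psi$ with $f^2/\psi$:

$$\int\Big(D\psi\;D(f^2/\psi)+\nabla_y\psi\cdot\nabla_y(f^2/\psi)+(2+v-e(v))f^2\Big)=0 .$$

Put $\beta=f\,D\psi/\psi\le0$. The first term equals $2\beta\,Df-\beta^2$, which is at most $(Df)_-^2$. The second term is at most $|\nabla_yf|^2$. ∎

## 5. Proof of Theorem 3

Normalize the minimizer $u$ in $L^2$. In both problems it minimizes, on the unit sphere of $L^2$, a functional

$$\mathcal F(u)=\int\big(|\nabla_Au|^2+U|u|^2\big)-c\|u\|_p^\sigma .$$

For (M) we have $\sigma=p$, and real trial functions give $\mathcal F(u)\le e(U)$. For (S) we have $\sigma=2$, and $c$ is the minimum of the quotient. This minimum is positive by (13) and Lemma 9, and $\mathcal F(u)=-\lambda<e(U)$.

**Step 1: the rearrangement is a minimizer.** Put

$$f=u^*,\qquad \mu=\tfrac{c\sigma}{2}\|f\|_p^{\sigma-p},\qquad v=U-\mu f^{p-2}.$$

The potential $v$ is attractive, with $q=p/(p-2)>d/2$. By (13) and Lemma 9,

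$$e(v)\le\mathcal R(f)+\int vf^2\le\int\big(|\nabla_Au|^2+U|u|^2-\mu|u|^p\big)=:\Lambda . \tag{15}$$

In both problems, $\Lambda=\mathcal F(u)-c(\frac\sigma2-1)\|u\|_p^\sigma<e(U)$. Multiplication by $f^{p-2}\in L^q$ is relatively form compact. So $e(v)$ is an eigenvalue, with a normalized eigenfunction $\psi>0$.

Convexity of $t\mapsto t^{\sigma/2}$ and Hölder's inequality give

$$c\|\psi\|_p^\sigma-c\|f\|_p^\sigma\ \ge\ \mu\|f\|_p^{p-2}\big(\|\psi\|_p^2-\|f\|_p^2\big)\ \ge\ \mu\int f^{p-2}(\psi^2-f^2).$$

Since $\psi$ is real, it follows that

$$\mathcal F(\psi)\le e(v)+\mu\|f\|_p^p-c\|f\|_p^\sigma\le\Lambda+\mu\|f\|_p^p-c\|f\|_p^\sigma=\mathcal F(u).$$

As $u$ is a minimizer, all these inequalities are equalities. Equality in Hölder's inequality gives $\psi=f$, so $f$ is a positive minimizer. Equality in (15) gives

$$\Lambda=e(v),\qquad\int|\nabla_Au|^2=\mathcal R(f),\qquad\int U|u|^2=\int Uf^2 . \tag{16}$$

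**Step 2: $Df<0$ for $r>0$.** The positive function $f$ is smooth by elliptic regularity. By (14), $\partial_rf\le-rf<0$, and hence $\partial_rv>0$ for $r>0$.

On $\{x_1>0\}$, the function $k=\partial_{x_1}(e^{r^2/2}f)$ is nonpositive. Differentiating the equation for $f$ gives

$$-\Delta k+2z\cdot\nabla_zk+(4+v-e(v))k=-(\partial_{x_1}v)\,e^{r^2/2}f<0 .$$

A zero of $k$ in this half-space would be a maximum point, at which the left side is nonnegative. So $k<0$ there.

**Step 3: $|u|$ is a translate of $f$.** The Euler–Lagrange equation and Kato's inequality give $-\Delta|u|\le(C+\mu|u|^{p-2})|u|$. Since $|u|^{p-2}\in L^q$ with $q>d/2$, the local subsolution estimate shows that $u$ is bounded and tends to zero at infinity. Elliptic regularity then gives $u\in C^1$.

By (16), equality holds in (10) for a.e. $y$, and $\int|\nabla_y|u||^2=\int|\nabla_yf|^2$. Lemma 8 gives

$$|u(z,y)|=f(z-\xi(y),y)\qquad\text{for a.e. }y .$$

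On $\{y:f(0,y)>\varepsilon\}$, the point $\xi(y)$ is the barycentre of $(|u(\cdot,y)|-\varepsilon)_+^2$. So $\xi$ has a $C^1$ representative, and the identity holds everywhere. Differentiate it in $y$. The cross term is odd in $z-\xi(y)$, so

$$\int|\nabla_y|u||^2=\int|\nabla_yf|^2+\frac12\int|\nabla_y\xi|^2\,|\partial_rf|^2 .$$

Thus $\xi$ is constant.

Suppose that $\xi\ne0$. Since $f$ is strictly decreasing in $r$, for all $y$ and $R>0$ we have

$$\int_{|z|<R}f(z-\xi,y)^2\,dz<\int_{|z|<R}f(z,y)^2\,dz .$$

If $U$ is active, the layer-cake formula then contradicts the last identity in (16). If $U$ is not active, magnetic translations preserve $\mathcal F$, and we replace $u$ by $T_{-\xi}u$. In either case we may now assume that $|u|=f$.

**Step 4: the phase is constant.** Since $rf\in L^2$, the function $u$ lies in the form domain of $H=-\Delta+r^2+v$. The identity $\Lambda=e(v)$ reads

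$$\langle u,(H-2L)u\rangle=e(v).$$

The potential $v$ is active by Step 2. Corollary 2(i) with $N=1$ gives $u=e^{i\alpha}f$.

Finally, let $d=2$ and $U=0$ in (S). A multiple of $f$ is a positive radial solution in $\Sigma$ of $-\Delta f+(|x|^2+\lambda)f=f^{p-1}$. Hirose and Ohta [HO] proved that this solution is unique for all $p>2$ and $\lambda>-2$. This gives the last assertion. ∎

## 6. The planar Gross–Pitaevskii functional

### 6.1 Uniqueness of the radial profile

We need uniqueness at fixed mass rather than at fixed frequency. I know of no reference covering every $a<a^*$, so a proof is included. In this section $\partial_1,\partial_2$ are the real partial derivatives.

Let $\Sigma_r$ be the space of real radial functions in $\Sigma$, with $\|f\|_\Sigma^2=\int(|\nabla f|^2+|x|^2f^2)$. Call $f\in\Sigma_r$ a **stable solution** if $f>0$, $\|f\|_2=1$,

$$-\Delta f+|x|^2f-af^3=\mu f \tag{17}$$

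for some $\mu\in\mathbb R$, and the operator

$$\mathcal M=-\Delta+|x|^2-3af^2-\mu$$

is nonnegative as a form on $f^\perp=\{h\in\Sigma_r:\int fh=0\}$. Solutions of (17) in $\Sigma$ are Schwartz functions, by the usual bootstrap for the harmonic oscillator.

**Lemma 10.** Let $a\ge0$, and let $f\in\Sigma_r$ be a positive solution of (17). Then $f^2$ is a strictly convex function of $s=r^2$.

*Proof.* The function $f'^2-(r^2-\mu)f^2+\frac a2f^4$ has derivative $-2f'^2/r-2rf^2<0$ and tends to zero at infinity. So it is positive. At a critical point of $f$ this gives $r^2-\mu<\frac a2f^2$, and hence $\Delta f<0$. Thus $f''<0$ at every critical point, which forces $f'<0$ on $(0,\infty)$.

Differentiate (17). On the quadrant $\{x_1>0,\ x_2>0\}$,

$$\mathcal M(-\partial_1f)=2x_1f>0,$$

$$\mathcal M(\partial_1\partial_2f)=-2x_1\partial_2f-2x_2\partial_1f+6af\,\partial_1f\,\partial_2f>0 .$$

Since $-\partial_1f$ is a positive supersolution, $\mathcal M$ is nonnegative on the quadrant with Dirichlet boundary conditions. The function $k=\partial_1\partial_2f$ vanishes on the boundary of the quadrant. Therefore

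$$0\le\langle k_-,\mathcal Mk_-\rangle=-\int k_-\,\mathcal Mk ,$$

with integrals over the quadrant. Hence $k\ge0$ there.

Write $f(x)=\phi(|x|^2)$. Then $k=4x_1x_2\phi''$, so $\phi''\ge0$. Consequently $(\phi^2)''=2\phi'^2+2\phi\phi''>0$. ∎

**Lemma 11.** For a stable solution with $a\ge0$, the form $\mathcal M$ is coercive on $f^\perp$.

*Proof.* For $a=0$, $f$ is the Gaussian and the claim is clear. Let $a>0$. Since $\Sigma$ embeds compactly in $L^2$, it suffices to exclude a null vector $0\ne h\in f^\perp$. Such a vector is smooth and satisfies $\mathcal Mh=-\gamma f$. After changing the sign of $h$, we may assume $\gamma\ge0$.

With $\dot f=f+x\cdot\nabla f$, we have

$$\mathcal Mf=-2af^3,\qquad\mathcal M\dot f=2\mu f-4|x|^2f,\qquad\int f\dot f=0 .$$

Pairing with $h$ gives

$$\int fh=0,\qquad\int|x|^2fh=0,\qquad\int f^3h=\frac\gamma{2a}\ge0 . \tag{18}$$

We claim that $\{r>0:h(r)>0\}$ is an interval. Otherwise let $h_1,h_2$ be the restrictions of $h$ to two of its components. Then $\langle h_i,\mathcal Mh_i\rangle=-\gamma\int fh_i\le0$. Choose $t>0$ so that $k=h_1-th_2\in f^\perp$. Then $\langle k,\mathcal Mk\rangle\le0$, so $k$ is a null vector and $\mathcal Mk$ is a multiple of $f$. But $k$ vanishes on the nonempty open set where $h<0$. So this multiple is zero, and uniqueness for the radial ODE gives $k=0$, a contradiction.

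Thus $\{h>0\}=(s_1,s_2)$ in the variable $s=r^2>0$. If $s_1=0$, then $(s-s_2)h\le0$. If $s_2=\infty$, then $(s-s_1)h\ge0$. Both cases contradict the first two identities in (18).

So $0<s_1<s_2<\infty$. Let $\ell(s)$ be the affine function that agrees with $f^2$ at $s_1$ and $s_2$. By Lemma 10, $(f^2-\ell)h\le0$, with strict inequality on $(s_1,s_2)$. Hence

$$\int f^3h=\int(f^2-\ell)fh<0,$$

which contradicts (18). ∎

**Proposition 12.** For each $0\le a_0<a^*$, there is at most one stable solution with $a=a_0$.

*Proof.* At a stable solution, the linearization of (17) and of the constraint is

$$(h,\nu)\mapsto\Big(\mathcal Mh-\nu f,\ 2\int fh\Big).$$

This map from $\Sigma_r\times\mathbb R$ to $\Sigma_r^*\times\mathbb R$ is Fredholm of index zero. It is injective by Lemma 11. The implicit function theorem gives a locally unique $C^1$ curve of solutions $(f_a,\mu_a)$.

Nearby solutions on this curve are stable. Coercivity is an open condition. Positivity persists because $\mu_a$ remains the lowest eigenvalue of $-\Delta+|x|^2-af_a^2$, which is simple and isolated.

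Follow the curve downwards from $a_0$, and put $E(a)=\mathcal E_a(f_a)$. By (3),

$$E(a)\ge\Big(1-\frac a{a^*}\Big)\|f_a\|_\Sigma^2,\qquad|E'(a)|=\frac12\|f_a\|_4^4\le\frac{E(a)}{a^*-a_0}.$$

By Gronwall's inequality, $(f_a,\mu_a)$ stays bounded. It is then precompact, by the compact embeddings of $\Sigma$ in $L^2$ and $L^4$ and by (17). Its limit points are stable solutions. So the curve extends to all of $[0,a_0]$.

At $a=0$ the only positive normalized solution is the Gaussian. For two such curves, the set of parameters where they agree is therefore nonempty. It is closed, and it is open by local uniqueness. So it contains $a_0$. ∎

### 6.2 Proofs of Theorem 4 and Corollary 5

Fix $0<a<a^*$. On $H^1_A(\mathbb R^2)$ put

$$\mathcal G(u)=\int\Big(|\nabla_Au|^2-2|u|^2-\frac a2|u|^4\Big),\qquad g=\inf_{\|u\|_2=1}\mathcal G(u).$$

The following is the usual concentration-compactness argument [EL].

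**Lemma 13.** After magnetic translations, every minimizing sequence for $g$ has a subsequence that converges in $L^2$ to a minimizer.

*Proof.* The Gaussian shows that $g<0$. The quadratic part of $\mathcal G$ is nonnegative, so $\mathcal G(u)\ge g\|u\|_2^4$ whenever $\|u\|_2\le1$.

A minimizing sequence $u_n$ is bounded in $H^1_A$, by (3) and the diamagnetic inequality. Since $g<0$, we have $\liminf\|u_n\|_4>0$. By Lions's lemma [Li, Lemma I.1] applied to $|u_n|$, some unit discs carry a fixed positive amount of mass. So, after magnetic translations, a subsequence converges weakly and a.e. to some $u$ with $t=\|u\|_2^2>0$.

The Brezis–Lieb lemma gives

$$g=\mathcal G(u)+\lim\mathcal G(u_n-u)\ge\big(t^2+(1-t)^2\big)g .$$

Hence $t=1$. The convergence is then strong in $L^2$ and in $L^4$, and $u$ is a minimizer. ∎

**Proof of Theorem 4.** Minimizers of $\mathcal G$ exist by Lemma 13. By Theorem 3, each has the form $e^{i\alpha}T_\xi f$, where $f$ is a positive radial minimizer. For normalized $u\in\Sigma$,

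$$\mathcal G(u)+2=\mathcal E_a(u)-2\langle u,Lu\rangle . \tag{19}$$

So $f$ minimizes $\mathcal E_a$ among normalized real functions, and is therefore a stable solution. By Proposition 12 it is unique. Call it $Q_a$.

Applying (19) to $u$ and to $\bar u$ gives (4) and its equality cases. The remaining statements follow from $\langle T_\xi Q_a,L\,T_\xi Q_a\rangle=|\xi|^2$. ∎

**Proof of Corollary 5.** The function $\tilde u=\Omega^{-1/2}u(\cdot/\sqrt\Omega)$ is a normalized minimizer of

$$\mathcal G(\tilde u)+\frac\kappa\Omega\int(|x|^2-\Omega)^2|\tilde u|^2 .$$

Use the trial function $T_\xi Q_a$ with $|\xi|^2=\Omega$. For $\Omega\ge1$ this gives

$$\mathcal G(\tilde u)\le g+\kappa\int\big(2|x|^4+8|x|^2\big)Q_a^2 .$$

Along any sequence with $\kappa\to0$ and $\Omega\ge1$, the functions $\tilde u$ thus form a minimizing sequence for $g$. The minimizers for $g$ are the functions $e^{i\alpha}T_\xi Q_a$, so Lemma 13 gives the claim. ∎

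## References

[AGLM] X. An, L. Guo, X. Luo, R. Molle, *Qualitative analysis of energy ground states for magnetic focusing Gross–Pitaevskii equations*, arXiv:2608.28392.

[AHS] J. Avron, I. Herbst, B. Simon, *Schrödinger operators with magnetic fields III*, Comm. Math. Phys. 79 (1981), 529–572.

[BC] F. Barthe, D. Cordero-Erausquin, *A Gaussian correlation inequality for plurisubharmonic functions*, arXiv:2207.03847.

[BL] H. J. Brascamp, E. H. Lieb, *On extensions of the Brunn–Minkowski and Prékopa–Leindler theorems*, J. Funct. Anal. 22 (1976), 366–389.

[BNV] D. Bonheure, M. Nys, J. Van Schaftingen, *Properties of ground states of nonlinear Schrödinger equations under a weak constant magnetic field*, J. Math. Pures Appl. 124 (2019), 123–168.

[BS] B. Baumgartner, R. Seiringer, *On the ordering of energy levels in homogeneous magnetic fields*, arXiv:math-ph/0011031.

[BZ] J. E. Brothers, W. P. Ziemer, *Minimal rearrangements of Sobolev functions*, J. Reine Angew. Math. 384 (1988), 153–179.

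[CFM] D. Cordero-Erausquin, M. Fradelizi, B. Maurey, *The (B) conjecture for the Gaussian measure of dilates of symmetric convex sets and related problems*, J. Funct. Anal. 214 (2004), 410–427.

[CGL] M. Correggi, Y. Guo, Y. Luo, *From giant vortex states to bright solitons in rapidly rotating Bose–Einstein condensates with attractive interactions*, arXiv:2611.27928.

[DELL] J. Dolbeault, M. J. Esteban, A. Laptev, M. Loss, *Interpolation inequalities and spectral estimates for magnetic operators*, Ann. Henri Poincaré 19 (2018), 1439–1463.

[E] L. Erdős, *Rayleigh-type isoperimetric inequality with a homogeneous magnetic field*, Calc. Var. Partial Differential Equations 4 (1996), 283–292.

[EL] M. J. Esteban, P.-L. Lions, *Stationary solutions of nonlinear Schrödinger equations with an external magnetic field*, in: Partial Differential Equations and the Calculus of Variations I, Birkhäuser, 1989, 401–449.

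[GLP] Y. Guo, Y. Luo, S. Peng, *Existence and asymptotic behavior of ground states for rotating Bose–Einstein condensates*, arXiv:2106.14369.

[GLY] Y. Guo, Y. Luo, W. Yang, *The nonexistence of vortices for rotating Bose–Einstein condensates with attractive interactions*, Arch. Ration. Mech. Anal. 238 (2020), 1231–1281.

[GWY] Y. Guo, S. Wu, C. Yao, *Qualitative properties of ground states for the stationary magnetopolaron with a weak magnetic field*, arXiv:2608.27071.

[H] L. Hörmander, *$L^2$ estimates and existence theorems for the $\bar\partial$ operator*, Acta Math. 113 (1965), 89–152.

[HO] M. Hirose, M. Ohta, *Uniqueness of positive solutions to scalar field equations with harmonic potential*, Funkcial. Ekvac. 50 (2007), 67–100.

[K] M. K. Kwong, *Uniqueness of positive solutions of $\Delta u-u+u^p=0$ in $\mathbb R^n$*, Arch. Ration. Mech. Anal. 105 (1989), 243–266.

[LCS] E. Lundh, A. Collin, K.-A. Suominen, Phys. Rev. Lett. 92 (2004), 070401.

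[Li] P.-L. Lions, *The concentration-compactness principle in the calculus of variations. The locally compact case, part 2*, Ann. Inst. H. Poincaré Anal. Non Linéaire 1 (1984), 223–283.

[LL] E. H. Lieb, M. Loss, *Analysis*, 2nd ed., Amer. Math. Soc., 2001.

[Mo] B. Mottelson, Phys. Rev. Lett. 83 (1999), 2695.

[RS] M. Reed, B. Simon, *Methods of Modern Mathematical Physics I*, revised ed., Academic Press, 1980.

[Sh] S. Sherman, *A theorem on convex sets with applications*, Ann. Math. Statist. 26 (1955), 763–767.

[Si] B. Simon, *Schrödinger semigroups*, Bull. Amer. Math. Soc. 7 (1982), 447–526.

[T] M. C. Tsatsos, *Attractive Bose–Einstein condensates in three dimensions under rotation*, arXiv:1103.2684.

[WGS] N. K. Wilkin, J. M. F. Gunn, R. A. Smith, *Do attractive bosons condense?*, Phys. Rev. Lett. 80 (1998), 2265.

[WZ] S. Wu, H. Zhang, *Axial symmetry and strong-field behavior of magnetopolaron ground states*, arXiv:2610.11936.
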